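\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\head}[1]{\vskip .1in\noindent{\bf #1}\ \ }

\begin{document}

\centerline{\bf GEODESIC FLOWS as FACTORS}
\centerline{\bf of BRANCHING ANOSOV FLOWS in $3$-MANIFOLDS}
\vskip .2in
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

In this article we show that an Anosov flow in dimension $3$ can have an Anosov flow of larger dimension as a factor. The geodesic flow of every closed hyperbolic $3$-manifold, a flow in dimension $5$, is a finite to one factor of an Anosov flow in a closed $3$-manifold. Branching of the stable and unstable foliations is what makes this possible: no $\R$-covered flow has such a factor. We determine the branching of the flows constructed here, and deduce a rigidity property of group invariant Peano curves.

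\vskip .1in

An Anosov flow in a $3$-manifold is {\em $\R$-covered} if the lifts of its weak foliations to the universal cover have Hausdorff leaf spaces. Otherwise it has {\em branching}. The $\R$-covered flows were described by Barbot \cite{Ba} and Fenley \cite{Fe1}. In \cite{Fe2} Fenley proved that branching is rigid: non separated leaves are periodic, and there are finitely many of them up to covering translations. Examples with branching have mostly come from cutting and pasting, either along transverse tori \cite{Fr-Wi,Bo-La,BBY} or by surgery on closed orbits \cite{Fe2,Bo-Ia}. The examples below come from the sphere at infinity instead.

Geodesic flows in higher dimensions have long been studied through low dimensional models. Bowen \cite{Bow} showed that each of them is a finite to one factor of a suspended subshift. That model is one dimensional and has totally disconnected cross sections. It is natural to ask for a model which is itself an Anosov flow in a closed manifold of smaller dimension. For hyperbolic automorphisms of tori there is no such thing, since a semiconjugacy between two of them is affine \cite{Frk}. If singularities are allowed there is Arnoux's example \cite{Ar}, in which a Peano curve maps a pseudo-Anosov homeomorphism onto an automorphism of the $3$-torus.

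Our main result is the following. A factor map is a continuous surjection sending oriented orbits to oriented orbits; see section $2$.

\head{Theorem A} {\em Let $M$ be a closed hyperbolic $3$-manifold. There is a smooth transitive Anosov flow in a closed orientable $3$-manifold $N$, and a factor map
$$h: N \rightarrow T^1M$$
onto the geodesic flow of $M$, whose fibers are finite of bounded cardinality.

If $M$ is orientable and carries a quasigeodesic flow, for instance if it fibers over the circle, then $h$ can be chosen so that every point in a dense $G_\delta$ set of full Liouville measure has exactly one preimage.}
\vskip .1in

So the geodesic flow of a fibered hyperbolic $3$-manifold is obtained from a $3$-dimensional Anosov flow by finite identifications over a negligible set. Transitive Anosov flows in dimension $3$ have Birkhoff sections \cite{Fr}. Hence, with finitely many exceptions, the closed geodesics of any closed hyperbolic $3$-manifold are listed with bounded repetition by the periodic orbits of a single pseudo-Anosov map of a compact surface.

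Theorem A comes from a construction which makes sense in any dimension. Let $M$ be closed and negatively curved, with fundamental group $G$ and universal cover $X$. An {\em invariant Peano curve} for $M$ is a minimal action of $G$ on a circle $S$ together with a continuous equivariant map $f: S \rightarrow \partial X$. The first examples with $\dim M = 3$ are due to Cannon and Thurston \cite{Ca-Th}, and others arise from quasigeodesic flows \cite{Fra,Fe3}. Two invariant Peano curves are {\em compatible} if each element of $G$ preserves the orientations of both circles or reverses both. Every curve is compatible with itself, and any two become compatible in a cover of degree at most two. We write $v^-, v^+$ for the endpoints of the geodesic tangent to $v \in T^1X$.

\head{Theorem B} {\em Let $f^-: S^- \rightarrow \partial X$ and $f^+: S^+ \rightarrow \partial X$ be compatible invariant Peano curves for $M$. Then
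$$N \ = \ \{ (s,t,v) \in S^- \times S^+ \times T^1X \ | \ v^- = f^-(s), \ v^+ = f^+(t) \} \, / \, G$$
is a closed orientable $3$-manifold. The geodesic flow induces a flow $\Phi$ in $N$. In each component of $N$ this flow is orbit equivalent to a smooth transitive Anosov flow, and the projection to $T^1M$ is a factor map with fibers of bounded cardinality.}
\vskip .1in

The closest earlier work is that of Fenley, Mann and Potrie \cite{FMP}. They had the idea of pulling back the forward endpoint of a geodesic by an invariant Peano curve. This produces Anosov flows in circle bundles over $M$, and with them they disproved Verjovsky's conjecture in dimension $4$. Here both endpoints are pulled back, and the manifold has dimension $3$ whatever the dimension of $M$. Forgetting the coordinate $s$ shows that their flows are also finite to one factors of ours. Their flows have no branching in the codimension one foliation. In dimension $3$ the situation is the opposite:

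\head{Theorem C} {\em Suppose an Anosov flow in a closed $3$-manifold has as a factor the geodesic flow of a closed negatively curved manifold of dimension at least $3$. Then it is not $\R$-covered.}
\vskip .1in

No assumption on the fibers of the factor map is made here.

For the flows of theorem B the branching can be read from the two curves. Let $I \subset S^-$ be a closed arc and $t \in S^+$. We say that $(I,t)$ is a {\em contact} if $f^+(t)$ is in $f^-(I)$ but not in $f^-(\partial I)$, and there is an open arc $J$ with endpoint $t$ so that $f^+(J) \cap f^-(I) = \emptyset$. In other words $f^+$ arrives at the set $f^-(I)$ from the outside at time $t$. The {\em length} of a branching is the number of leaves in a maximal set of leaves which are non separated from each other on a given side.

\head{Theorem D} {\em For the flow of theorem B, the branching of the stable foliation corresponds to the contacts, in the sense of proposition \ref{contact}. Its length is at most the largest cardinality of a fiber of $f^-$. The same holds for the unstable foliation with the two curves exchanged. In particular infinite branching does not occur.}
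\vskip .1in

The structure theorem of \cite{Fe2} now becomes a statement about sphere filling curves.

\head{Corollary E} {\em Let $f^-, f^+$ be any two invariant Peano curves for a closed negatively curved manifold. If $(I,t)$ is a contact, then $t$ and $f^+(t)$ are fixed by a non trivial element of $G$. As $I$ varies, these points $t$ lie in finitely many $G$-orbits.}
\vskip .1in

The two curves need not be related. For example they may come from two fibrations of $M$ in different faces of the Thurston norm ball.

When both curves come from one fibration, the singularities of the monodromy reappear as the branching of a nonsingular flow:

\head{Theorem F} {\em Let $M$ be an orientable hyperbolic $3$-manifold fibering over the circle with closed fiber, and let $f^- = f^+$ be the Cannon-Thurston map. The lengths of branching of $\Phi$ are exactly the numbers $p-1$, where $p \geq 3$ is the number of prongs at a singularity of the monodromy.}
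\vskip .1in

Some limits of these results should be stated. We construct no new Peano curves, so theorem A is proved only when $M$ has dimension $3$. We do not know whether it holds for hyperbolic manifolds of higher dimension. We also do not classify the $3$-dimensional Anosov flows which have a factor of larger dimension.

\vskip .1in

Section $2$ collects the results that we quote. Section $3$ measures arcs in the circle by the visual size of their images. Theorems B and A are proved in section $4$, and theorem C in section $5$. Section $6$ contains theorem D and corollary E, and the last section treats fibered manifolds.

\section{Background}

Let $\Phi, \Psi$ be flows without fixed points in closed manifolds $N, P$. A {\em factor map} is a continuous surjection $h: N \rightarrow P$ with
$$h(\Phi_\tau (p)) = \Psi_{\alpha(p,\tau)}(h(p)),$$
where $\alpha$ is continuous and each $\alpha(p,\cdot)$ is an increasing homeomorphism of $\R$ fixing $0$. The composition of a factor map with an orbit equivalence is again a factor map.

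A continuous flow without fixed points in a closed $3$-manifold is {\em topologically Anosov} \cite{Ba-Ma} if:

(i) it preserves two topologically transverse $2$-dimensional foliations, called stable and unstable, which meet along the orbits;

(ii) for every $\epsilon > 0$, two sufficiently close points in a local stable leaf have forward orbits which, after reparametrization, stay $\epsilon$ close and are asymptotic;

(iii) there is $\epsilon_0 > 0$ so that two points in a local stable leaf, not in the same local orbit, have backward orbits which do not stay $\epsilon_0$ close under any reparametrization;

(iv) conditions (ii) and (iii) hold for the unstable foliation with time reversed.

\begin{theorem}[Shannon \cite{Sh}] \label{shannon}
A transitive topologically Anosov flow in a closed orientable $3$-manifold is orbit equivalent to a smooth Anosov flow.
\end{theorem}

Let $\Phi$ be an Anosov flow in a closed connected $3$-manifold $N$. The orbit space $\oo$ of the lifted flow in $\widetilde N$ is a plane with two transverse foliations \cite{Ba,Fe1}. A stable leaf and an unstable leaf of $\oo$ meet at most once. We will use the {\em rectangle property} \cite[section 3]{Fe2}. If two stable leaves both meet the unstable leaves $H$ and $H'$, then every stable leaf meeting $H$ between them also meets $H'$ between them, and the foliations are a product in the enclosed region.

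\begin{theorem}[Fenley {\cite[theorems A, C, E]{Fe2}}] \label{fenley}
If two distinct stable leaves of $\oo$ are not separated, then some non trivial element of $\pi_1(N)$ leaves both of them invariant. Up to the action of $\pi_1(N)$ there are finitely many such leaves.
\end{theorem}

\begin{theorem}[Barbot \cite{Ba}, Fenley \cite{Fe1}] \label{rcovered}
An $\R$-covered Anosov flow is transitive, and is either orbit equivalent to a suspension or skewed. In the skewed case, after passing to a finite cover,
$$\oo = \{ (a,b) \in \R^2 \ | \ a < b < a+1 \}.$$
The unstable leaves are $a = const$ and the stable leaves are $b = const$. The fundamental group acts diagonally, by homeomorphisms of $\R$ commuting with $a \mapsto a+1$. A non trivial element fixing $(a,b)$ also fixes $(b,a+1)$, and it translates these two orbits in opposite directions.
\end{theorem}

From now on $M$ is a closed negatively curved manifold of dimension $n \geq 2$, scaled so that the curvature is at most $-1$. Its geodesic flow, in $T^1M$ or $T^1X$, is denoted by $g_\tau$. It is Anosov and topologically transitive in $T^1M$, and preserves the Liouville measure. Hopf coordinates identify $T^1X$ with the product of $\R$ and the set of pairs of distinct points of $\partial X \cong {\bf S}^{n-1}$.

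Each $x \in X$ defines a visual metric $d_x(\xi,\zeta) = e^{-(\xi | \zeta)_x}$ in $\partial X$ \cite{Bou}. This family is $G$-equivariant and continuous in $x$. We have $d_x \leq 1$, with equality for the two ends of a geodesic through $x$. Also
$$d_y(\xi,\zeta) = d_x(\xi,\zeta) \, \exp \tfrac12 \big( \beta_\xi(x,y) + \beta_\zeta(x,y) \big),$$
where $\beta_\xi(x,y) = \lim_{z \rightarrow \xi} \big( d(x,z) - d(y,z) \big)$.

\begin{lemma} \label{visual}
Let $x(\tau)$ be a unit speed geodesic from $\xi$ to $\eta$. For each $\zeta \in \partial X$ the function $\tau \mapsto d_{x(\tau)}(\xi,\zeta)$ is non increasing. It tends to $0$ as $\tau \rightarrow +\infty$, uniformly for $\zeta$ in a compact subset of $\partial X - \{\eta\}$. If $\zeta \neq \xi$ it tends to $1$ as $\tau \rightarrow -\infty$.
\end{lemma}

\begin{proof}
For $\sigma < \tau$ we have $\beta_\xi(x(\sigma),x(\tau)) = -(\tau - \sigma)$ and $\beta_\zeta(x(\sigma),x(\tau)) \leq \tau - \sigma$. This gives monotonicity. If $\zeta \neq \eta$ then $\beta_\zeta(x(0),x(\tau)) \rightarrow -\infty$ as $\tau \rightarrow +\infty$, so the limit is $0$. It is uniform on compact sets by Dini's theorem. Reversing the geodesic, $d_{x(\tau)}(\eta,\zeta) \rightarrow 0$ as $\tau \rightarrow -\infty$ when $\zeta \neq \xi$. Since $d_{x(\tau)}(\xi,\eta) = 1$, the last claim follows from the triangle inequality.
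\end{proof}

\section{Invariant Peano curves}

Fix an invariant Peano curve $f: S \rightarrow \partial X$. Arcs are assumed to be non degenerate.

\begin{lemma} \label{interior}
The map $f$ is onto, and the image of every arc has non empty interior.
\end{lemma}

\begin{proof}
The image of $f$ is closed and invariant, and $G$ acts minimally in $\partial X$, so $f$ is onto. Let $I$ be a closed arc. By minimality in $S$ and compactness, finitely many translates of $I$ cover $S$. Then finitely many translates of the compact set $f(I)$ cover $\partial X$, so $f(I)$ has interior.
\end{proof}

The action on $S$ is only by homeomorphisms, so expansion cannot be measured by derivatives. We measure it in the sphere.

\begin{definition}
For $x \in X$ and a closed arc $I$ containing $s$, let
$$r_x(s,I) = \max_{u \in I} \, d_x(f(s),f(u)).$$
For $s \neq s'$ let $\delta_x(s,s')$ be the smaller of the two values $r_x(s,I)$, where $I$ is one of the two arcs joining $s$ to $s'$. Let $\delta_x(s,s) = 0$.
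\end{definition}

The function $\delta$ is continuous in $(x,s,s')$ and satisfies $\delta_{gx}(gs,gs') = \delta_x(s,s')$ for $g \in G$. By lemma \ref{interior} it vanishes only when $s = s'$.

\begin{lemma} \label{gauge}
Let $s \neq s'$ and let $x(\tau)$ be a geodesic from $f(s)$ to a point $\eta$.

(1) $\delta_{x(\tau)}(s,s') \rightarrow 1$ as $\tau \rightarrow -\infty$.

(2) If $\eta \notin f(I)$ for one of the arcs $I$ joining $s$ to $s'$, then $\delta_{x(\tau)}(s,s')$ is non increasing in $\tau$ and tends to $0$ as $\tau \rightarrow +\infty$.
\end{lemma}

\begin{proof}
Each of the two arcs contains a point whose image is not $f(s)$, so (1) follows from lemma \ref{visual}. In (2), the other arc $I'$ contains a preimage of $\eta$. Hence $r_{x(\tau)}(s,I') = 1$ and $\delta_{x(\tau)}(s,s') = r_{x(\tau)}(s,I)$ for all $\tau$. Now apply lemma \ref{visual} to the compact set $f(I)$.
\end{proof}

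The next fact is due to Fenley, Mann and Potrie \cite{FMP}. It has a short proof in the present terms.

\begin{lemma} \label{finite}
The fibers of $f$ are finite, of bounded cardinality.
\end{lemma}

\begin{proof}
Let $C \subset X$ be a compact set whose translates cover $X$. Since $\delta$ is uniformly continuous over $C$, there is $K$ so that for $y \in C$, any $K+1$ distinct points of $S$ include two with $\delta_y < 1/2$. Let $s_1, \dots, s_k$ be distinct points with the same image $\xi$. By lemma \ref{gauge}(1), a point $x$ far enough along a ray to $\xi$ satisfies $\delta_x(s_i,s_j) \geq 1/2$ for all $i \neq j$. Translating $x$ into $C$ shows that $k \leq K$.
\end{proof}

\section{The flow of a pair of Peano curves}

Let $f^-, f^+$ be compatible invariant Peano curves. Let $\delta^-, \delta^+$ be the associated functions, and let $K^-, K^+$ be the largest cardinalities of their fibers. In the torus $S^- \times S^+$ consider the closed set
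$$Z = \{ (s,t) \ | \ f^-(s) = f^+(t) \}$$
and its complement $U$. By lemmas \ref{interior} and \ref{finite}, each horizontal circle $S^- \times \{t\}$ meets $Z$ in a finite, non empty set. So it meets $U$ in finitely many open arcs, which we call {\em horizontal arcs}. {\em Vertical arcs} are defined in the same way. Let
$$\widehat N = \{ (s,t,v) \ | \ v^- = f^-(s), \ v^+ = f^+(t) \}, \qquad \widehat \Phi_\tau(s,t,v) = (s,t,g_\tau v).$$
Hopf coordinates identify $\widehat N$ with $U \times \R$, and the flow with translation in $\R$. Therefore $\widehat N$ is a $3$-manifold.

The set $\widehat N$ is closed in $S^- \times S^+ \times T^1X$, so the projection $\widehat h: \widehat N \rightarrow T^1X$ is proper. It is also equivariant. It follows that $G$ acts freely, properly discontinuously and cocompactly in $\widehat N$. By compatibility $G$ preserves the orientation of the torus, and it commutes with $\widehat \Phi$. Hence $N = \widehat N / G$ is a closed orientable $3$-manifold with a flow $\Phi$. The induced map $h: N \rightarrow T^1M$ satisfies $h \circ \Phi_\tau = g_\tau \circ h$. Its fiber over the class of $v$ is in bijection with
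\begin{equation} \label{fiber}
(f^-)^{-1}(v^-) \times (f^+)^{-1}(v^+),
\end{equation}
and so has at most $K^- K^+$ points.

\begin{proposition} \label{anosov}
The flow $\Phi$ is topologically Anosov. Its stable leaves are the images of the sets $A \times \R$ with $A$ a horizontal arc, and its unstable leaves are those with $A$ a vertical arc.
\end{proposition}

\begin{proof}
These sets form two transverse, $G$-invariant foliations of $U \times \R$ which meet along the orbits. This is condition (i).

Let $d$ be a metric in $\widehat N$ lifted from $N$, and let $d_T$ be a metric in $T^1X$ lifted from $T^1M$. For $p = (s,t,v)$ and $p' = (s',t',v')$, with $v$ based at $x$, put
$$D(p,p') = d_T(v,v') + \delta^-_x(s,s') + \delta^+_x(t,t').$$
For any two sequences, $D(p_k,p'_k) \rightarrow 0$ if and only if $d(p_k,p'_k) \rightarrow 0$. Indeed both functions are $G$-invariant, so we may pass to a subsequence and assume that $p_k$ converges to a point $p$. Then each of the two conditions says that $p'_k \rightarrow p$. Thus $D$ can be used in place of $d$.

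Let $p = (s,t,v)$ and $p' = (s',t,v')$ be in the same stable leaf, and let $x(\tau)$ be the geodesic tangent to $v$. If $s = s'$ the points are in the same orbit, so assume $s \neq s'$. They are joined in $S^-$ by an arc $I$ with $f^+(t) \notin f^-(I)$.

The term $\delta^+$ is zero along both orbits. By lemma \ref{gauge}(2), the term $\delta^-_{x(\tau)}(s,s')$ decreases to $0$. The vectors $v, v'$ have the same forward endpoint. So after a time shift their forward orbits are asymptotic, and if $v'$ is close to $v$ the shift is small and the orbits remain close. This proves (ii).

Choose $\epsilon_0$ so small that $\epsilon_0$ close paths in $N$ lift to $\epsilon_0$ close paths in $\widehat N$, and that $d \leq \epsilon_0$ implies $D < 1/2$. The coordinates $s, s'$ are constant along the two orbits. Hence for any $\tau, \sigma$,
$$D(\widehat \Phi_\tau (p), \widehat \Phi_\sigma (p')) \ \geq \ \delta^-_{x(\tau)}(s,s').$$
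By lemma \ref{gauge}(1) the right side tends to $1$ as $\tau \rightarrow -\infty$. This proves (iii). Exchanging the curves and reversing time gives (iv).
\end{proof}

\begin{proposition} \label{transitive}
Let $N_0$ be a component of $N$. Then $h(N_0) = T^1M$, and $\Phi$ is transitive in $N_0$.
\end{proposition}

\begin{proof}
A non empty open set $W \subset N$ contains the image of a box $I^- \times I^+ \times [a,b] \subset U \times \R$. In Hopf coordinates $\widehat h$ maps this box onto $f^-(I^-) \times f^+(I^+) \times [a,b]$. By lemma \ref{interior}, $h(W)$ contains a non empty open set $B$. In particular $h(N_0)$ is a closed invariant set with interior. As the geodesic flow is transitive, $h(N_0) = T^1M$.

Suppose that the sets $\Phi_k(W)$, $k = 0, 1, 2, \dots$, were pairwise disjoint. Since $g_k(B) \subset h(\Phi_k(W))$, each point of $T^1M$ would lie in at most $K^- K^+$ of the sets $g_k(B)$. This is impossible, because these sets all have the same positive Liouville measure and the total measure is finite. So $\Phi_1$ has no wandering point. By Baire's theorem the forward recurrent points are dense in $N$, and so are the backward recurrent points.

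Now let $W \subset N_0$ be open, non empty and invariant, and let $p \in W$ be forward recurrent. Any orbit in the stable leaf of $p$ is forward asymptotic to the orbit of $p$. So it enters $W$, and is therefore contained in $W$. Hence $\overline W$ is the closure of a union of stable leaves, and so is itself a union of stable leaves. In the same way it is a union of unstable leaves. By the local product structure $\overline W$ is open, and therefore $\overline W = N_0$. This proves transitivity.
\end{proof}

\begin{proof}[Proof of theorem B]
Combine propositions \ref{anosov} and \ref{transitive} with theorem \ref{shannon} and the description (\ref{fiber}) of the fibers.
\end{proof}

\begin{proof}[Proof of theorem A]
By Agol's theorem \cite{Ag}, $M$ has an orientable finite cover $M'$ which fibers over the circle. The group $\pi_1(M')$ acts on the circle at infinity of the fiber. The action is minimal, since that of the fiber subgroup already is. Cannon and Thurston \cite{Ca-Th} constructed a continuous equivariant map $f$ from this circle to $\partial {\bf H}^3$. Apply theorem B with $f^- = f^+ = f$, take a component, and compose with the covering $T^1M' \rightarrow T^1M$. This proves the first statement.

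Suppose now that $M$ is orientable and has a quasigeodesic flow. By Frankel and Landry \cite{Fr-La} it has a quasigeodesic pseudo-Anosov flow. This yields an invariant Peano curve $f$ for $M$ itself \cite{Fe3}. For this curve the set of points of $\partial {\bf H}^3$ with more than one preimage has Lebesgue measure zero \cite{FMP}.

Apply theorem B with $f^- = f^+ = f$. In Hopf coordinates the Liouville measure is in the Lebesgue class. By (\ref{fiber}), the set of points of $T^1M$ with exactly one preimage has full measure, and so is dense. It is a $G_\delta$, because the diameter of the fibers of $h$ is upper semicontinuous. Finally every component of $N$ maps onto $T^1M$, so $N$ is connected.
\end{proof}

\section{Factors force branching}

\begin{proof}[Proof of theorem C]
Let $h: N \rightarrow T^1M$ be a factor map from an Anosov flow in a closed connected $3$-manifold, with $n = \dim M \geq 3$. We are free to replace $N$ by a finite cover. Lift $h$ to a map $\widetilde N \rightarrow T^1X$. This is equivariant for a homomorphism $\varphi: \pi_1(N) \rightarrow G$, and it sends oriented orbits onto oriented geodesics. Their endpoints define continuous maps
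$$e^-, \, e^+ : \oo \rightarrow \partial X.$$
Forward asymptotic orbits have images which are a bounded distance apart in the future. So $e^+$ is constant in stable leaves, and likewise $e^-$ is constant in unstable leaves. If $\gamma \neq id$ preserves an orbit, then $\varphi(\gamma)$ translates the image geodesic non trivially, in the corresponding direction.

Since $h$ is onto, the countably many $G$-translates of $e^+(\oo)$ cover $\partial X$. The set $e^+(\oo)$ is $\sigma$-compact, so by Baire's theorem it has non empty interior.

Assume that the flow is $\R$-covered. By theorem \ref{rcovered} it is transitive, so the periodic orbits are dense in $\oo$. There are two cases.

\vskip .08in
\noindent \underline{Case 1} \ The flow is orbit equivalent to a suspension.

Then $\pi_1(N)$ is solvable, so $\varphi(\pi_1(N))$ is cyclic. Every periodic orbit maps to the axis of this cyclic group. By density $e^+$ takes at most two values, a contradiction.

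\vskip .08in
\noindent \underline{Case 2} \ The flow is skewed.

In the coordinates of theorem \ref{rcovered}, the orbit $(a,b)$ maps to the geodesic from $e^-(a)$ to $e^+(b)$. Here we regard $e^-, e^+$ as continuous functions on $\R$. Let $\gamma \neq id$ fix $(a,b)$. Then $(a,b)$ and $(b,a+1)$ both map to the axis of $\varphi(\gamma)$, with opposite orientations. Therefore
$$e^-(b) = e^+(b), \qquad e^+(a+1) = e^-(a).$$
By density these identities hold everywhere. So $e^-$ and $e^+$ are the same function $e$, which has period $1$. The two ends of a geodesic are distinct, so $e(a) \neq e(b)$ whenever $a < b < a+1$. Hence $e^+(\oo)$ is a Jordan curve. A Jordan curve has empty interior in ${\bf S}^{n-1}$ when $n \geq 3$, again a contradiction.
\end{proof}

\section{Branching structure}

We return to the flow of section $4$. Let $U_0$ be a component of $U$. Then $U_0 \times \R$ covers a component $N_0$ of $N$. The orbit space $\oo$ of the lifted flow in $\widetilde N_0$ is therefore the universal cover of $U_0$. Let
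$$q: \oo \rightarrow U_0$$
be the covering map. It is equivariant for a homomorphism $\varphi: \pi_1(N_0) \rightarrow G$. It maps each stable leaf homeomorphically onto a horizontal arc, and each unstable leaf onto a vertical arc. We call the $S^+$ coordinate of a stable leaf its {\em height}.

Let $(I,t)$ be a contact, with arc $J$ as in the definition. Put
$$R = \big( I \times (J \cup \{t\}) \big) - Z.$$
This is a rectangle with finitely many points removed from the interior of its side $I \times \{t\}$, and at least one point is removed. We call the components of $(I \times \{t\}) - Z$ the {\em top arcs} of $R$. The set $R$ is contractible. If it lies in $U_0$, it lifts to $\oo$.

\begin{proposition} \label{contact}
In any lift of $R$ to $\oo$, the top arcs lie in distinct stable leaves, which are not separated from each other. Conversely, any two distinct non separated stable leaves contain top arcs of a lift of such a set $R$.
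\end{proposition}

\begin{proof}
As $t' \in J$ tends to $t$, the lift of the segment $I \times \{t'\}$ accumulates on each of the lifted top arcs. So their leaves are not separated.

Suppose that two lifted top arcs were in the same leaf $L$. Let $(z,t) \in Z$ be a point of $I \times \{t\}$ between them. Join the two arcs by a path in $L$ and by a path in the lift of $R$. The $S^-$ coordinate of the first path avoids $z$. That of the second stays in $I$ and passes from one side of $z$ to the other. Together they form a loop in $\oo$ whose $S^-$ coordinate has degree $\pm 1$. This is impossible, as $\oo$ is simply connected.

Conversely, let $L \neq L'$ be non separated. Height is continuous on the leaf space, so they have the same height $t$. Choose $p \in L$ and $p' \in L'$, with $q(p) = (s,t)$ and $q(p') = (s',t)$. Let $\sigma, \sigma'$ be short unstable segments through $p, p'$ with the same range of heights. They are in distinct unstable leaves, since height is injective along an unstable leaf.

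There are stable leaves meeting both $\sigma$ and $\sigma'$, at heights tending to $t$. These heights are not equal to $t$, because $L \neq L'$. We may assume that they all lie on one side of $t$. By the rectangle property there is an open arc $J$ with endpoint $t$ so that every leaf meeting $\sigma$ at a height $t' \in J$ also meets $\sigma'$.

The segment of this leaf between $\sigma$ and $\sigma'$ varies continuously with $t'$. It projects injectively to an arc of $S^-$ from $s$ to $s'$, so this arc $I$ does not depend on $t'$. Thus $I \times J \subset U$, that is, $f^+(J) \cap f^-(I) = \emptyset$. The points $(s,t)$ and $(s',t)$ are not in $Z$. The lift of $(I \times (J \cup \{t\})) - Z$ containing these segments also contains $p$ and $p'$. If $I \times \{t\}$ missed $Z$ we would have $L = L'$. Hence $(I,t)$ is a contact.
\end{proof}

\begin{proof}[Proof of theorem D]
It remains to bound the length. Let $L_1, \dots, L_m$, with $m \geq 2$, be distinct stable leaves of height $t$ which are non separated on a given side. Choose a short unstable segment through a point of each of them. By the rectangle property, all the nearby leaves on that side meet all these segments. Apply the proof above to the two outermost segments. It gives one contact $(I,t)$ for which every $L_i$ contains a top arc. So $I$ contains at least $m-1$ preimages of $f^+(t)$.

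It cannot contain all of them. Otherwise the closure of $S^- - I$ would have a compact image missing $f^+(t)$. Since $f^-$ is onto, $f^-(I)$ would then be a neighborhood of $f^+(t)$. This contradicts $f^+(J) \cap f^-(I) = \emptyset$. Therefore $m \leq K^-$. The unstable case is symmetric.
\end{proof}

\begin{proof}[Proof of corollary E]
After passing to a subgroup of index at most two, the curves are compatible. The actions of this subgroup are still minimal. Indeed its minimal sets are finitely many disjoint closed sets covering the circle, which is connected.

By proposition \ref{contact}, a contact $(I,t)$ gives a branching leaf $L$ of height $t$, in the orbit space associated to some component $U_0$ of $U$. By theorem \ref{fenley} there is $\gamma \neq id$ preserving $L$. It acts on the periodic orbit in $L$ by a non trivial translation. So $g = \varphi(\gamma)$ translates a geodesic non trivially, and $g \neq id$. Since $\gamma$ preserves $L$, the element $g$ fixes $t$, and hence it fixes $f^+(t)$.

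The compact manifold $N$ has finitely many components, so the components of $U$ fall into finitely many $G$-orbits. For each of them, theorem \ref{fenley} gives finitely many orbits of branching leaves. Their heights lie in finitely many $G$-orbits.
\end{proof}

\section{Fibered manifolds}

Let $M$ be as in theorem F, and let $f: S \rightarrow \partial {\bf H}^3$ be the Cannon-Thurston map. Let $\Lambda^+, \Lambda^-$ be the invariant geodesic laminations of the monodromy, lifted to the universal cover of the fiber.

We recall their properties \cite{Ca-Bl,Ca-Th}. They have no isolated leaves. Their complementary regions are ideal polygons, and a singularity with $p$ prongs corresponds to polygons with $p$ sides. Two leaves of one lamination share an endpoint only if they are adjacent sides of a polygon. A leaf of $\Lambda^+$ and a leaf of $\Lambda^-$ never share an endpoint.

Each lamination defines a closed equivalence relation in $S$. Its non trivial classes are the vertex sets of the polygons, and the pairs of endpoints of the remaining leaves. The fibers of $f$ with more than one point are exactly the non trivial classes of these two relations.

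\begin{proof}[Proof of theorem F]
We find all contacts $(I,t)$. Fix $t$ and a side of $t$, and let $J$ be a small open arc ending at $t$ on that side. The interior of $I$ has to contain a preimage of $f(t)$. It cannot contain $t$, because then $J$ would meet $I$. So $f^{-1}(f(t))$ is a non trivial class, say of $\Lambda^+$.

\vskip .08in
\noindent \underline{Case 1} \ The class is a pair $\{t,s\}$.

The corresponding leaf is not a side of a polygon, so it is a limit of leaves on both sides. There are then leaves with one endpoint in $J$ and the other arbitrarily near $s$. If $s$ were in the interior of $I$, then $f(J)$ would meet $f(I)$. So there is no contact in this case.

\vskip .08in
\noindent \underline{Case 2} \ The class is the vertex set $t = t_0, t_1, \dots, t_{p-1}$ of a polygon.

Number the vertices cyclically, so that $J$ lies in the arc $A$ between $t_0$ and $t_1$ which contains no other vertex. Let $B = S - \overline A$. The side from $t_0$ to $t_1$ is a limit of leaves with one endpoint in $J$ and the other tending to $t_1$. As in case 1, $t_1$ is not in the interior of $I$. The endpoints of $I$ are not vertices, and $I$ contains a vertex, so $I \subset B$. Therefore $I$ contains at most the $p-2$ vertices $t_2, \dots, t_{p-1}$.

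Conversely, let $I \subset B$ be a closed arc containing these $p-2$ vertices in its interior. A non trivial class of $\Lambda^+$ which meets $A$ is contained in $A$, so it misses $I$. The $\Lambda^-$ class of $t_0$ is trivial and the relation is closed. Hence, when $J$ is small, every $\Lambda^-$ class meeting $J$ is near $t_0$ and also misses $I$. It follows that $f(J) \cap f(I) = \emptyset$. So $(I,t)$ is a contact with exactly $p-1$ top arcs.

\vskip .08in
By proposition \ref{contact} and the proof of theorem D, each polygon with $p$ sides gives stable branching of length $p-1$, and there is no other stable branching. The involution $(s,t,v) \mapsto (t,s,-v)$ reverses the flow, so the same holds for the unstable foliation.
\end{proof}

\end{document}
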